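\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmpl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\mathbb Q_l}
\newcommand{\Zl}{\mathbb Z_l}
\newcommand{\bQl}{\overline{\mathbb Q}_l}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak g}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ind}{ind}
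\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Algebraic monodromy groups of number fields at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every prime $l$, every connected reductive group over $\bQl$ is the Zariski closure of the image of a finitely ramified representation of $\Gal(\overline\Q/\Q)$, and that the image of complex conjugation can be prescribed. More generally, over any number field, we find necessary and sufficient conditions for a Galois realization of the component group of $G$ to lift to a Zariski-dense $l$-adic representation. Here $G$ is any linear algebraic group for which $[G^0,G^0]$ is perfect. The proof deforms an Artin representation by a limiting form of Ramakrishna's method.
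\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with absolute Galois group $\Gamma_F$, and let $l$ be a prime. The inverse Galois problem asks which finite groups are quotients of $\Gamma_F$. For its $l$-adic analogue, call a linear algebraic group $G$ over $\bQl$ an \emph{$l$-adic monodromy group for $\Gamma_F$} if some continuous homomorphism
$$\rho:\Gamma_F\to G(\bQl)$$
has Zariski-dense image. Tang \cite{tang} proved that a connected reductive group is an $l$-adic monodromy group for $\Gamma_\Q$ once $l$ is large in terms of the group. Two questions remain.

Question 1: Is the restriction on $l$ necessary?

Question 2: Which disconnected or non-reductive groups occur?

We answer Question 1, and we answer Question 2 for a class containing all reductive groups and all connected perfect groups. As Question 2 includes the inverse Galois problem, we regard a continuous surjection $\theta:\Gamma_F\to\pi_0(G)$ as given. Let $F_\theta$ be the field it cuts out. Let $Y_\theta$ be the Galois group over $F_\theta$ of the compositum of its $\Zl$-extensions, tensored with $\bQl$. Put
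$$P=[G^0,G^0],\qquad A=G^0/P=A_s\times A_u,$$
where $A_s$ is a torus and $A_u$ is a vector group. The group $\pi_0(G)$ acts on $Y_\theta$, $A_s$ and $A_u$.

\begin{thm}[Main Theorem]\label{main}
Let $F$ be any number field and $l$ any prime. Let $G$ be a linear algebraic group over $\bQl$ with $[P,P]=P$. A continuous surjection $\theta:\Gamma_F\to\pi_0(G)$ lifts to a continuous homomorphism $\rho:\Gamma_F\to G(\bQl)$ with Zariski-dense image if and only if the following hold.
\begin{enumerate}[(a)]
\item For each real place $v$, with complex conjugation $c_v$, the component $\theta(c_v)$ contains an element $g_v$ with $g_v^2=1$.
\item $\Hom_{\pi_0(G)}(Y_\theta,W\otimes\bQl)\neq0$ for each simple $\Q[\pi_0(G)]$-submodule $W$ of $X_*(A_s)\otimes\Q$.
\item The representation $A_u$ of $\pi_0(G)$ is a quotient of $Y_\theta$.
\end{enumerate}
In that case, for any choice of the $g_v$, we can make $\rho(c_v)$ conjugate to $g_v$ under $G^0$ for all real $v$. If $G^0$ is reductive, we can at the same time make $\rho$ unramified outside a finite set.
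\end{thm}

\begin{rmk}\label{leopoldt}
For a representation $V$ of $\pi_0(G)$ over $\bQl$, class field theory gives
$$\dim\Hom_{\pi_0(G)}(Y_\theta,V)\geq[F:\Q]\dim V-\sum_{v\mid\infty}\dim V^{\Gamma_{F_v}}+\dim V^{\Gamma_F},$$
with equality if Leopoldt's conjecture holds for $F_\theta$. So $W$ satisfies (b) unless $F$ is totally real, $W$ is nontrivial, and every $c_v$ acts trivially on $W$. In that case Leopoldt's conjecture predicts that (b) fails.
\end{rmk}

This remark and the uniqueness of the $\Zl$-extension of $\Q$ give the following key cases.

\begin{cor}\label{key}
Let $l$ be any prime.
\begin{enumerate}
\item Let $G$ be connected reductive and let $g\in G(\bQl)$ satisfy $g^2=1$. There is a finitely ramified $\rho:\Gamma_\Q\to G(\bQl)$ with Zariski-dense image that sends complex conjugation to $g$.
\item A connected group with perfect derived group is an $l$-adic monodromy group for $\Gamma_\Q$ if and only if it has no quotient isomorphic to $\mathbb G_a^2$.
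\item If $F$ is totally imaginary and $G^0$ is reductive, then $G$ is an $l$-adic monodromy group for $\Gamma_F$ if and only if $\pi_0(G)$ is a Galois group over $F$.
\end{enumerate}
\end{cor}

The method also gives open image with coefficients in $\Zl$.

\begin{thm}\label{open}
Let $l$ be any prime, and let $G$ be a split connected reductive group over $\Zl$ whose center has dimension at most one. There is a finitely ramified continuous homomorphism $\Gamma_\Q\to G(\Zl)$ that has open image and cuts out a totally real field.
\end{thm}

For $l$ large, and without the last condition, Theorem \ref{open} is due to Tang \cite{tang2}, who also notes that the bound on the center is necessary. He uses the lifting theorem of Fakhruddin--Khare--Patrikis \cite{fkp}, which allows disconnected groups but needs $l$ to be large and prime to $|\pi_0(G)|$. For various groups and odd primes, Greenberg \cite{gre}, Cornut--Ray \cite{cr}, Maire \cite{maire}, Ray \cite{ray} and Lim--Maire \cite{lm} obtain large image with far less ramification than we do. In those constructions complex conjugation has non-central image, so they do not reach $\SL_2$, for which Ramakrishna gave examples in \cite{ram98,ram99}. Hajir--Larsen--Maire--Ramakrishna \cite{hlmr} realize open subgroups of many $l$-adic Lie groups when $\mu_l\not\subset F$, allowing infinitely many ramified primes. For such $l$, which are odd, their result already shows that connected perfect groups are monodromy groups.

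We do not claim that our representations are geometric, nor that they are finitely ramified when $G^0$ is not reductive. The next two examples show that the conditions in Theorem \ref{main} exclude some reductive groups, and that the hypothesis on $P$ should not be removable.

\begin{exmpl}
The normalizer of a maximal torus in $\SL_2$ is not an $l$-adic monodromy group for $\Gamma_\Q$, for any $l$.
\end{exmpl}
\begin{proof}
Its non-identity component consists of elements of order $4$, so (a) forces $F_\theta$ to be real quadratic. Then $Y_\theta$ is the trivial representation and (b) fails.
\end{proof}

\begin{exmpl}
Let $G=(\mathbb G_a^2\rtimes\mathbb G_m)^2$, with $\mathbb G_m$ acting by scalars. It satisfies (a)--(c) over $\Q$. Assume Greenberg's conjecture \cite{gre76} for real abelian fields: the maximal unramified abelian pro-$l$ extension of the cyclotomic $\Zl$-extension has finite degree. Then $G$ is not an $l$-adic monodromy group for $\Gamma_\Q$.
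\end{exmpl}
\begin{proof}
Let $\kappa$ be the cyclotomic character. A Zariski-dense representation gives two multiplicatively independent characters $\chi$ with $\dim H^1(\Q,\chi)\geq2$. For one of them, both $\chi$ and $\kappa\chi^{-1}$ have infinite order, and so are nontrivial on every $\Gamma_{\Q_q}$. Hence $H^2(\Q_q,\chi)=0$ for all $q$, while $H^1(\Q_q,\chi)$ is zero for $q\neq l$ and a line for $q=l$. By Greenberg's conjecture and inflation-restriction, a nontrivial even character has no nonzero everywhere locally trivial class in $H^1$. If $\chi$ is even, this gives $\dim H^1(\Q,\chi)\leq1$. If $\chi$ is odd, we apply it to $\kappa\chi^{-1}$, and Poitou--Tate duality and the Euler characteristic formula give $\dim H^1(\Q,\chi)=1$. Either way we have a contradiction.
\end{proof}

We now sketch the proof for reductive groups. We start from an Artin representation $\rho_0$ with no invariants on $\Lie P$, and look for $\rho$ close to $\exp(l^m\xi)\rho_0$, where $\xi$ is a cocycle and $m$ is very large. At a prime $q$ with $\log\Nm q=l^mt$, the elements $\exp(l^mH)$ and $\exp(l^mX)$ satisfy the tame relation if $[H,X]=tX$. We let $m$ tend to infinity while keeping the number of auxiliary primes fixed. In the limit the cohomological obstructions form a vector space in characteristic zero. The difficulties at small primes, which come from roots of unity and from the order of $\rho_0(\Gamma_F)$, are bounded torsion and disappear. Pairs of primes give a cocycle $\xi$ with large image, single primes then kill the obstruction space, and Newton's method produces $\rho$.

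The pairs of primes come from a version of the doubling method of Khare--Larsen--Ramakrishna \cite{klr}, arranged here to work for all $l$ and $F$. The single primes follow Ramakrishna \cite{ram99}. The two-step plan, and lifting through several powers of $l$ at once, are taken from \cite{fkp}. Limits of auxiliary primes were used by Sweeting \cite{swe}, and Lie algebra versions of the tame relations by Labute \cite{lab}. The use of Coxeter elements follows \cite{tang2}. For non-reductive groups we use a Scholz--Reichardt induction in the spirit of \cite{hlmr}.

\textbf{Notation}: Homomorphisms and cocycles of Galois groups are continuous. We write $\kappa$ for the $l$-adic cyclotomic character, and $\Gamma_{F,\Sigma}$ for the Galois group of the maximal extension of $F$ unramified outside $\Sigma$. Frobenius elements are arithmetic and correspond to uniformizers. We put $M/n=M/nM$. Throughout, $\g$ denotes the Lie algebra of $P=[G^0,G^0]$. For class field theory, Poitou--Tate duality and the Grunwald--Wang theorem we refer to \cite[Chapters VIII--IX]{nsw}.

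\section{Constructions of Artin representations}

\subsection{Two lemmas in Galois cohomology}
Both lemmas are well known; compare \cite[Theorem 2.5]{tang} for the first.

\begin{lem}\label{split}
Let $M$ be a finite $\Gamma_F$-module, and let $K/F$ be a finite Galois extension with $\Gamma_K$ acting trivially on $M$. Given $z_v\in H^1(F_v,M)$ for the real places $v$, there is a cocycle $z:\Gamma_F\to M$ with these local classes and with $z(\Gamma_K)=M$.
\end{lem}
\begin{proof}
By Chebotarev's theorem, a class in $H^1$ of the Cartier dual of $M$ that is trivial at all finite places is trivial at the real places. So Poitou--Tate duality gives a cocycle $z^0$ with the classes $z_v$. Let $n$ be the exponent of $M$. Enlarge $K$ so that it is totally imaginary, contains $\mu_n$, and satisfies $z^0(\Gamma_K)=0$. Choose primes $\mf q_x\nmid n$ of $K$, for $x\in M$, over distinct primes of $F$ that split completely in $K$. Let $\chi_x:\Gamma_K\to\Z/n$ be the Kummer character of an element with valuation $1$ at $\mf q_x$ and $0$ at all other conjugates of the chosen primes. The cocycle $\cores_{K/F}(\sum_x\chi_x\cdot x)$ has trivial class at the real places, and maps inertia at $\mf q_x$ onto $\langle x\rangle$. Add it to $z^0$.
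\end{proof}

\begin{lem}\label{tate}
Let $\Gamma_F$ act on $D\cong(\Q/\Z)^k$ through a finite quotient. A class in $H^2(F,D)$ that is trivial at all real places is trivial.
\end{lem}
\begin{proof}
Let $\Gamma_K$ act trivially on $D$, and let $D'$ be the kernel of the natural surjection $\operatorname{Ind}_{\Gamma_K}^{\Gamma_F}D\to D$. Tate's theorem $H^2(K,\Q/\Z)=0$ (see \cite[\S6]{serre}) shows that $H^2(F,D)$ injects into $H^3(F,D')$. By Poitou--Tate, the latter is the product of the groups $H^3(F_v,D')$ over the real places.
\end{proof}

\subsection{Constructions based on Coxeter elements}

\begin{prop}\label{artin}
Suppose that $G^0$ is reductive, and let $\theta$ and $g_v$ be as in Theorem \ref{main}(a). Then $\theta$ has a lift $\rho_0:\Gamma_F\to G(\bQl)$ with finite image such that $\g^{\rho_0(\Gamma_F)}=0$ and each $\rho_0(c_v)$ is $G^0$-conjugate to $g_v$.
\end{prop}
\begin{proof}
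Choose a Borel subgroup $B$ of $G^0$ and a maximal torus $T\subset B$, with Weyl group $\mc W$. Then $N_G(T)/T=\mc W\rtimes\pi_0(G)$, where $\pi_0(G)$ is identified with the stabilizer of $(B,T)$ modulo $T$. A semisimple automorphism stabilizes some such pair \cite[Theorem 7.5]{ste}, so we may assume that each $g_v$ stabilizes $(B,T)$.

For each connected component of the Dynkin diagram, let $w_+$ and $w_-$ be the products of the simple reflections in the two parts of its bipartition. The Coxeter elements $w_+w_-$ of the components generate an abelian group $C\subset\mc W$ with no nonzero fixed vector in $\g\cap\Lie T$. Since $w_-w_+=(w_+w_-)^{-1}$, the group $C$ is stable under $\pi_0(G)$. Lemma \ref{split}, with $z_v=0$, lifts $\theta$ to a surjection $\theta_1:\Gamma_F\to C\rtimes\pi_0(G)$ such that $\theta_1(c_v)$ is the image of a $G^0$-conjugate $g_v'\in N_G(T)$ of $g_v$.

Give $T=T(\bQl)$ the discrete topology. The obstruction to lifting $\theta_1$ to $N_G(T)$ lies in $H^2(F,T)$ and vanishes at the real places. As $T/T_{\rm tors}$ is uniquely divisible, Lemma \ref{tate} gives a lift $\rho_1$ with finite image. The elements $g_v'$ and $\rho_1(c_v)$ differ by classes in $H^1(F_v,T)$, and these come from $T[n]$ for some multiple $n$ of $3$. By Lemma \ref{split} we can twist $\rho_1$ by a cocycle in $T[n]$ to get a lift $\rho_0$ of $\theta_1$ whose image contains $T[n]$, with $\rho_0(c_v)$ conjugate to $g'_v$ under $T$. No root is trivial on $T[3]$, because $\langle\alpha,\alpha^\vee\rangle=2$. Hence $\g^{\rho_0(\Gamma_F)}\subset(\g\cap\Lie T)^C=0$.
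\end{proof}

\begin{prop}\label{artinZl}
Let $P$ be a split semisimple group over $\Zl$. There is a homomorphism $\rho_0:\Gamma_\Q\to P(\Zl)$ with finite image that is trivial on complex conjugation and has no nonzero invariants on $\Lie P_{\Ql}$.
\end{prop}
\begin{proof}
We may assume that $P$ is simply connected, and then that it is simple. It suffices to find finite abelian subgroups $D_1,D_2\subset P(\Zl)$ such that $D_2$ normalizes $D_1$ and $D_1D_2$ has no invariants. Indeed, two applications of Lemma \ref{split} realize $D_1\rtimes D_2$ by a totally real field.

If $P$ is not of type $C_n$ $(n\geq1)$, every root pairs oddly with some coroot. Take $D_1=T(\Z)$ for a split maximal torus $T$, and let $D_2$ be generated by a lift of a Coxeter element to the finite group $N_P(T)(\Z)$.

If $P=\mathrm{Sp}_{2n}$, let $D$ be the quaternion group of order $8$ for odd $l$, and the dicyclic group of order $12$ for $l=2$. It spans a quaternion algebra ramified at $\{2,\infty\}$, respectively $\{3,\infty\}$, so it embeds in $\SL_2(\Zl)$ and is absolutely irreducible on $\Ql^2$. The subgroup $D^n\subset\SL_2^n\subset\mathrm{Sp}_{2n}$ has the required form and no invariants.
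\end{proof}

\section{Auxiliary primes}\label{aux}

\subsection{Class field theory}
Fix a finite Galois extension $K/F$ containing $\mu_{l^2}$; in particular $K$ is totally imaginary. Put $\Delta=\Gal(K/F)$, $R=\Zl[\Delta]$ and $\delta=v_l(|\Delta|)$. Fix $\gamma_0\in\Gamma_K$ with $u:=\kappa(\gamma_0)\neq1$, and put $e=v_l(u-1)$. Fix a finite set $S$ of places of $F$ that contains those dividing $l\infty$ and those ramified in $K$, and for which $\mc O_{K,S}$ is a principal ideal domain.

Let $\Sigma\supset S$ be finite and let $n$ be a power of $l$. Write $U_\Sigma$ and $J_\Sigma$ for the pro-$l$ completions of $\mc O_{K,\Sigma}^\times$ and $\prod_wK_w^\times$, where $w$ runs over the finite places above $\Sigma$. The cokernel $C_\Sigma$ of the diagonal map $\iota:U_\Sigma\to J_\Sigma$ is the maximal abelian pro-$l$ quotient of $\Gamma_{K,\Sigma}$. Let $M$ be an $R$-module that is finite free over $\Z/n$. As $H^1(\Gamma_{K,\Sigma},\mu_n)=U_\Sigma/n$, the Poitou--Tate sequence is the $\Delta$-equivariant exact sequence
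\begin{equation}\label{PT}
\begin{split}
0\to H^1(\Gamma_{K,\Sigma},M)&\to\Hom(J_\Sigma,M)\to\Hom(U_\Sigma,M)\\
&\to H^2(\Gamma_{K,\Sigma},M)\to\textstyle\bigoplus_wH^2(K_w,M).
\end{split}
\end{equation}
Fix $a_0$ such that $l^{a_0}$ kills $\mu_{l^\infty}(K_w)$ for all finite $w$ above $S$. By local duality it kills $H^2(K_w,M)$ for those $w$.

Fix a generator $\zeta$ of $\mu_n$. An \emph{auxiliary prime modulo $n$} is a prime $q\notin\Sigma$ of $F$ that splits completely in $K(\mu_n)$, together with primes $\mf Q\mid\mf q\mid q$ of $K(\mu_n)$ and $K$, and a generator $\varpi$ of $\mf q\mc O_{K,\Sigma}$. Define a homomorphism $\ind:K_{\mf q}^\times\to\Z/n$ by
$$\ind\varpi=0,\qquad y^{(\Nm q-1)/n}\equiv\zeta^{\ind y}\pmod{\mf Q}\quad\text{for units }y.$$
We identify $\Gamma_{F_q}$ with $\Gamma_{K_{\mf q}}$. Its maximal pro-$l$ quotient has generators $\sigma,\tau$ and the single relation $\sigma\tau\sigma^{-1}=\tau^{\Nm q}$. We choose them so that, in $K_{\mf q}^\times/K_{\mf q}^{\times n}$, $\sigma$ corresponds to $\varpi$ and $\tau$ to a unit with $\ind=1$. Then
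\begin{equation}\label{coords}
U_{\Sigma\cup\{q\}}=U_\Sigma\oplus R\varpi,\qquad J_{\Sigma\cup\{q\}}/n=(J_\Sigma\oplus R\sigma\oplus R\tau)/n.
\end{equation}
The component of $y\in K^\times$ above $q$ is $\sum_{g\in\Delta}g\big(v_{\mf q}(g^{-1}y)\sigma+\ind(g^{-1}y)\tau\big)$.

For $\gamma\in\Gamma_{K(\mu_n)}$ put
$$\beta(\gamma)=(\bar\gamma,k_\gamma)\in C_\Sigma/n\times\Hom(U_\Sigma,\Z/n),$$
where $\bar\gamma$ is the image of $\gamma$ and $\gamma(y^{1/n})=\zeta^{k_\gamma(y)}y^{1/n}$. Suppose that $\beta(\Fr_{\mf Q})=(x,\phi)$ with $x\in J_\Sigma$. Then $\ind=\phi$ on $U_\Sigma$. Moreover, by reciprocity, we can multiply $\varpi$ by a $\Sigma$-unit so that its image in $J_\Sigma/n$ is $-x$.

\begin{defn}
A finite Galois extension $\Omega/F$ is \emph{admissible} if it contains $K(\mu_n)$, is unramified outside $\Sigma$, and $l^{2e}$ kills $H^1(\Gal(\Omega/K),\mu_n)$.
\end{defn}

The last condition holds when $\Omega/K$ is abelian: then $\gamma_0$ is central, so $u-1$ kills $H^1$.

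\begin{lem}\label{indep}
If $\Omega$ is admissible, then $\beta(\Gamma_\Omega)$ contains $(l^e\bar\gamma,l^{3e}\phi)$ for all $\gamma\in\Gamma_\Omega$ and all $\phi\in\Hom(U_\Sigma,\Z/n)$.
\end{lem}
\begin{proof}
Conjugation by $\gamma_0$ acts on the group $\beta(\Gamma_\Omega)$ by $(x,\phi)\mapsto(x,u\phi)$. So this group contains $l^e$ times the product of its two projections. An element of $U_\Sigma/n\subset K^\times/K^{\times n}$ orthogonal to the second projection becomes an $n$-th power in $\Omega$, and is therefore killed by $l^{2e}$. Hence the second projection contains $l^{2e}\Hom(U_\Sigma,\Z/n)$.
\end{proof}

\subsection{The doubling argument}

\begin{prop}\label{double}
Let $\Omega$ be admissible and let $\chi:J_\Sigma\to\Z/n$ be a homomorphism. There are auxiliary primes $q\neq q'$ modulo $n$, with maps $\ind$ and $\ind'$, such that:
\begin{enumerate}
\item $q$ and $q'$ split completely in $\Omega$, and the primes of $K$ above them have trivial Frobenius in $C_\Sigma/n$;
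\item the homomorphism $l^{5e}\chi+\ind-u\ind'$ on $J_{\Sigma\cup\{q,q'\}}$ comes from a character of $\Gamma_{K,\Sigma\cup\{q,q'\}}$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a multiple $\chi_1$ of $l^{4e}\chi$ with $(u-1)\chi_1=l^{5e}\chi$. By Lemma \ref{indep} there is an $l^e$-th power $\gamma$ in $\Gamma_\Omega$ with $\beta(\gamma)=(0,\chi_1\iota)$. Let $\Omega'$ be the maximal abelian extension of $\Omega$ of exponent dividing $n$ that is unramified outside $\Sigma$. It is finite, and $\beta$ is trivial on $\Gamma_{\Omega'}$.

Let $\mc P$ be the infinite set of primes $\mf Q$ of $\Omega$, outside $\Sigma$ and of degree one over $F$, whose Frobenius in $\Omega'/\Omega$ is $\gamma$. Make each of them an auxiliary prime by choosing a generator $\varpi_{\mf Q}$ that is trivial in $J_\Sigma/n$. These primes satisfy (1), and $\ind_{\mf Q}=\chi_1\iota$ on $U_\Sigma$. So the homomorphism in (2) kills $U_\Sigma$ for any two of them. By \eqref{PT}, it remains to find $\mf Q,\mf Q'\in\mc P$, over distinct primes of $F$, with
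\begin{equation}\label{goal}
\ind_{\mf Q}(y)=u\ind_{\mf Q'}(y)\quad\text{for all $\Delta$-conjugates $y$ of $\varpi_{\mf Q}$ and $\varpi_{\mf Q'}$.}
\end{equation}

Call the function $g\mapsto\ind_{\mf Q}(g\varpi_{\mf Q})$ on $\Delta$ the \emph{color} of $\mf Q$. There are finitely many colors. Let $\lambda_1,\dots,\lambda_p$ be those that occur infinitely often, and choose representatives $\mf Q_1,\dots,\mf Q_p$ over distinct primes of $F$. Write $\mf q_k,\varpi_k,\ind_k$ for their data.

The homomorphism $\chi_1-\ind_k$ on $J_\Sigma\times K_{\mf q_k}^\times$ kills $U_\Sigma$ and $\varpi_k$. So it comes from a character $\omega_k$ of $\Gamma_K$ unramified outside $\Sigma$ and $\mf q_k$. If $\mf r\neq\mf q_k$ is a prime of $\mc O_{K,\Sigma}$ with a generator $y$ that is trivial in $J_\Sigma/n$, reciprocity gives $\omega_k(\Fr_{\mf r})=\ind_k(y)$. For each prime $w=g\mf q_k$, with $g\in\Delta$, let
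$$f_w:\Gamma_\Omega\to(\Z/n)^2$$
have as its coordinates the Kummer character of $g\varpi_k$ and the $g$-conjugate of $\omega_k$. It is unramified outside $\Sigma$ and $w$. For $\mf Q'\in\mc P$ not above $w$,
\begin{equation}\label{fw}
f_w(\Fr_{\mf Q'})=\big(\ind_{\mf Q'}(g\varpi_k),\ \ind_k(g^{-1}\varpi_{\mf Q'})\big).
\end{equation}

Let $B_w\subset(\Z/n)^2$ be generated by the images of the inertia groups above $w$. It surjects onto both factors. Conjugation by $\gamma_0$ shows that it is stable under $(x,y)\mapsto(ux,y)$, so $B_w\supset l^e(\Z/n)^2$. Modulo $B_w$, the map $f_w$ therefore factors through $\Gal(\Omega'/\Omega)$ and kills $l^e$-th powers. Thus
$$f_w(\gamma\Gamma_{\Omega'})\subset B_w.$$
For $g\neq1$ we may take $\mf Q'=\mf Q_k$ in \eqref{fw}, and we find $(\lambda_k(g),\lambda_k(g^{-1}))\in B_w$. For $g=1$ this pair is zero. In both cases, as $u\equiv1\pmod{l^e}$,
$$y_w:=\big(u^{-1}\lambda_k(g),\ u\lambda_k(g^{-1})\big)\in B_w.$$
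The inertia groups above $w$ lie in $\Gamma_{\Omega'}$, and $f_{w'}$ kills them for $w'\neq w$. So some $\gamma'\in\gamma\Gamma_{\Omega'}$ has $f_w(\gamma')=y_w$ for all $w$ at once. By Chebotarev's theorem, infinitely many $\mf Q'\in\mc P$ have $f_w(\Fr_{\mf Q'})=y_w$ for all $w$. One of them lies over a new prime of $F$ and has color $\lambda_k$ for some $k$. By \eqref{fw}, the pair $\mf Q_k,\mf Q'$ satisfies \eqref{goal}.
\end{proof}

\begin{cor}\label{scholz}
Let $\Lambda$ be an $R$-module that is finite free over $\Zl$. Let $X_1,\dots,X_s\in\Lambda$ be a $\Zl$-basis of a sublattice containing $l^b\Lambda$. Let $\Omega$ be admissible, and let $z_v\in H^1(F_v,\Lambda/n)$ be given for the finite $v\in\Sigma$. We can successively adjoin to $\Sigma$ auxiliary primes $q_1,q_1',\dots,q_s,q_s'$ modulo $n$, all split completely in $\Omega$, and find a cocycle $z:\Gamma_F\to\Lambda/n$ unramified outside the enlarged set, such that $z$ has class $l^{5e+b+\delta}z_v$ at each finite $v\in\Sigma$ and
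$$z(\sigma_i)=z(\sigma_i')=0,\qquad z(\tau_i)=X_i,\qquad z(\tau_i')=-uX_i.$$
\end{cor}
\begin{proof}
The restrictions of the $z_v$ define $y\in\Hom(J_\Sigma,\Lambda/n)$. Write $l^by=\sum_i\chi_iX_i$ with $\chi_i:J_\Sigma\to\Z/n$. Apply Proposition \ref{double} to each $l^\delta|\Delta|^{-1}\chi_i$ in turn, extended by zero at the primes already adjoined. We get characters $\tilde\chi_i$ of $\Gamma_K$. Each $\tilde\chi_i$ is locally trivial above the earlier pairs by construction, and above the later pairs by (1). By the double coset formula, $z=\cores_{K/F}(\sum_i\tilde\chi_iX_i)$ is as required.
\end{proof}

\section{A limiting form of Ramakrishna's method}\label{ram}

\subsection{Congruence subgroups}\label{setup}
Let $E/\Ql$ be a finite Galois extension with ring of integers $\mc O$. Let $G\subset\GL_d$ be an algebraic group over $E$, and let $\rho_0:\Gamma_F\to G(E)$ have finite image. After a change of basis, the image lies in $\mc G=G(E)\cap\GL_d(\mc O)$. Take $K$ as in Section \ref{aux} with $\rho_0(\Gamma_K)=1$. Then $\Delta$ acts on $\g=\Lie P$ and on the lattice $\Lambda=\g\cap M_d(\mc O)$. Put
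$$G_\nu=G(E)\cap(1+l^\nu M_d(\mc O)),\qquad P_\nu=P(E)\cap G_\nu.$$

Fix $N$ and put $M=\Lambda/l^N$. The following facts are standard, for $\nu$ and $m$ large in terms of $N$. We have $P_\nu=\exp(l^\nu\Lambda)$, and this identifies $P_\nu/P_{\nu+N}$ with $M$. The group $G_N$ centralizes this quotient. The natural map $P_{\nu+a}/P_{\nu+a+N}\to P_\nu/P_{\nu+N}$ is multiplication by $l^a$. Finally,
\begin{equation}\label{exp}
\exp(Y+l^\nu Y')\equiv\exp(l^\nu Y')\exp(Y)\pmod{P_{\nu+N}}\qquad(Y\in l^m\Lambda,\ Y'\in\Lambda).
\end{equation}

A \emph{representation of level $\nu$} is a finitely ramified homomorphism $r:\Gamma_F\to\mc G/P_\nu$ congruent to $\rho_0$ modulo $G_N$. The obstruction to lifting it to level $\nu+N$ is a class in $H^2$ with coefficients in $M$. If $l^a$ kills this class, then $r\bmod P_{\nu-a}$ lifts to level $\nu-a+N$. Here we may work with $\Gamma_F$, or with any $\Gamma_{F,\Sigma}$ through which $r$ factors.

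The rest of this section proves the following theorem, and its hypotheses are in force throughout.

\begin{thm}\label{deform}
Suppose that $P$ is split semisimple and $\g^\Delta=0$. For every $m_0$ there is a finitely ramified homomorphism $\rho:\Gamma_F\to\mc G$, congruent to $\rho_0$ modulo $P_{m_0}$, whose image contains an open subgroup of $P(E)$.
\end{thm}

\subsection{Local deformation conditions}
We extend each root $\alpha$ of a split Cartan subalgebra $\mf t$ to a linear form on $\g$ that vanishes on the root spaces.

\begin{defn}
A \emph{local condition} at $(t,H,X)\in\Ql\times\g^2$ consists of an $E$-subspace $L\subset\g^2$ and a $\Ql$-analytic map $\Phi=(\Phi^1,\Phi^2)$ from a neighborhood of $(t,0)$ in $\Ql\times L$ to $\g^2$. We require that $\Phi(t,0)=(H,X)$, that the derivative along $L$ at $(t,0)$ is the inclusion of $L$, and that
$$[\Phi^1(t',x),\Phi^2(t',x)]=t'\,\Phi^2(t',x).$$
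\end{defn}

We use two types. In each formula below, the derivative in the variables other than $t'$ is injective at the base point, and we use it to identify the space of those variables with $L$.

\emph{Type I}, at $(0,0,X)$ with $X$ nilpotent. Choose $h$ with $[h,X]=X$. For $Z$ in the centralizer $\g^X$ and $Y$ in a complement of $\g^X$, put
$$\Phi=\exp(\ad Y)\,(t'h+Z,\ X),\qquad L=\g^X\times[\g,X].$$

\emph{Type II}, at $(t,H,0)$ with $H\in\mf t$ regular and $t=\alpha(H)\in\Ql$. For $Y\in[\mf t,\g]$, $Z\in\mf t\cap\ker\alpha$ and $X'\in\g_\alpha$, put
$$\Phi=\exp(\ad Y)\,\big((t'/t)H+Z,\ X'\big),\qquad L=\ker\alpha\times\g_\alpha.$$

In both cases $L$ is the sum of the spaces $L\cap\mf h^2$ over the simple ideals $\mf h$ of $\g$, and $\dim(L\cap\mf h^2)=\dim\mf h$.

\subsection{The global argument}
Let $I$ be a finite ordered set. Suppose that for each $j$ in an infinite set of positive integers we have successively adjoined to $S$ auxiliary primes $q_{i,j}$ $(i\in I)$ modulo $l^j$, obtaining a set $\Sigma_j$. By \eqref{coords} we have $U_{\Sigma_j}=U$ and $J_{\Sigma_j}/l^j=J/l^j$, where
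$$U=U_S\oplus\bigoplus_{i\in I}R\varpi_i,\qquad J=J_S\oplus\bigoplus_{i\in I}(R\sigma_i\oplus R\tau_i)$$
do not depend on $j$. The diagonal maps become $R$-linear maps $\iota_j:U\to J/l^j$. After passing to a subsequence they converge to an $R$-linear map $\iota:U\to J$. That is, for every $N$ we have $\iota_j\equiv\iota\pmod{l^N}$ for all large $j$. We always pass to such a subsequence.

\begin{defn}
A \emph{system} consists of such a sequence, a map $\xi\in\Hom_R(J,\g)$, and local conditions $(L_i,\Phi_i)_{i\in I}$ of type I or II, such that:
\begin{enumerate}
\item $t_{i,j}:=l^{-3j}\log\Nm q_{i,j}$ converges to some $t_i\in\Ql$;
\item $\xi\iota=0$, and the $\xi(\tau_i)$ span $\g$ over $\Ql$;
\item $(L_i,\Phi_i)$ is a local condition at $(t_i,\xi(\sigma_i),\xi(\tau_i))$.
\end{enumerate}
Let $V$ be the space of $\psi\in\Hom_R(J,\g)$ with $(\psi(\sigma_i),\psi(\tau_i))\in L_i$ for all $i$. The \emph{obstruction space} $\Ob$ is the cokernel of
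\begin{equation}\label{selmer}
V\to\Hom_R(U,\g),\qquad\psi\mapsto\psi\iota.
\end{equation}
\end{defn}

The kernel of \eqref{selmer} plays the role of the Selmer group, and the dual of $\Ob$ that of the dual Selmer group.

\begin{lem}\label{exist}
A system exists.
\end{lem}
\begin{proof}
Choose nilpotent elements $X_1,\dots,X_s\in\Lambda$ that form a $\Ql$-basis of $\g$. For each $j$, apply Corollary \ref{scholz} with $\Sigma=S$, $n=l^j$, $\Omega=K(\mu_{l^{4j}})$ and $z_v=0$. Then all the limits $t_i$ are zero. Let $\xi$ vanish on $J_S$ and on all $\sigma_i,\sigma_i'$, and send $\tau_i,\tau_i'$ to $X_i,-uX_i$. Modulo $l^j$, the map $\xi$ comes from $z|_{\Gamma_K}$, so $\xi\iota_j\equiv0$. Hence $\xi\iota=0$. Take conditions of type I.
\end{proof}

We need a theorem of Dixmier \cite[Th\'eor\`eme 2.1]{dix}: a polynomial vector field on a complex semisimple Lie algebra that annihilates all invariant polynomials has the form $H\mapsto[\varphi(H),H]$ with $\varphi$ polynomial. In particular, a linear vector field with this property equals $\ad Y$ for some $Y$.

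\begin{lem}\label{lie}
Let $\mc V$ be a finite-dimensional $\Ql[\Delta]$-module. Let $\xi,\psi:\mc V\to\g$ be $\Ql[\Delta]$-linear, with $\xi$ surjective and $\psi\neq0$. There are $x\in\mc V$, a split Cartan subalgebra $\mf t$, and a root $\alpha$ of $\mf t$, such that $\xi(x)$ is a regular element of $\mf t$, $\alpha(\xi(x))\in\Ql$, and $\alpha(\psi(x))\neq0$.
\end{lem}
\begin{proof}
Suppose not, and fix $\mf t$. Then $\alpha(g^{-1}\psi(x))=0$ whenever $g\in P(E)$ and $\xi(x)=gH$, with $H\in\mf t$ regular and $\alpha(H)=1$. As $\alpha$ and $g$ vary, the forms $\alpha\circ g^{-1}$ span $\g^*$. So $\psi$ kills $\ker\xi$, and $\psi=D\xi$ for a $\Ql[\Delta]$-linear map $D:\g\to\g$. For $\alpha,g,H$ as above,
\begin{equation}\label{D}
\alpha(g^{-1}D(gH))=0.
\end{equation}

We claim that $D$ is $E$-linear. Using the split $\Ql$-form of $P$, write $D=\sum_sD_s\circ s$, where $s$ runs over $\Gal(E/\Ql)$ and each $D_s$ is $E$-linear. The tuples $(s(g))_s$ are Zariski-dense in $\prod_sP$, being the rational points of the Weil restriction of $P$. So
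$$\sum_s\alpha\big(g_1^{-1}D_s(g_s\,s(H))\big)=0$$
for independent variables $g_s\in P$. For $s\neq1$, differentiation in $g_s$ gives $\alpha(g_1^{-1}D_s(g_s[Y,s(H)]))=0$ for all $Y\in\g$. The vectors $g_s[Y,s(H)]$ span $\g$ because $H$ is regular. Varying $g_1$ and $\alpha$, we get $D_s=0$, which proves the claim.

By scaling, \eqref{D} now holds for all regular $H\in\mf t$ and all roots. So $DH\in[\g,H]$ for $H$ in a Zariski-dense subset of $\g$, and the vector field $D$ annihilates the invariant polynomials. By Dixmier's theorem $D=\ad Y$. As $D$ commutes with $\Delta$, we have $Y\in\g^\Delta=0$. This contradicts $\psi\neq0$.
\end{proof}

\begin{prop}\label{kill}
There is a system with $\Ob=0$.
\end{prop}
\begin{proof}
Given a system with $\Ob\neq0$, we adjoin one prime so as to lower $\dim\Ob$.

The map \eqref{selmer} is a direct sum over the minimal $\Delta$-stable ideals of $\g$. Choose such an ideal $\mf h$ whose summand is not surjective. The module $J_S\otimes\Q$ is the sum of $\Ql[\Delta]^{[F:\Q]}$ and the permutation module on the finite places above $S$. By Dirichlet's unit theorem, $U_S\otimes\Q$ is isomorphic to a submodule of it. So in the $\mf h$-summand, the dimension of the source is at least that of the target. We obtain a nonzero $\psi\in V$, with values in $\mf h$, such that $\psi\iota=0$.

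Let $\mf a\subset R$ be the augmentation ideal. As $\g^\Delta=0$, both $\xi$ and $\psi$ vanish on $(J\otimes\Q)^\Delta$. So Lemma \ref{lie} applies to the complement $\mc V=\mf aJ\otimes\Q$. It gives $(x,\mf t,\alpha)$, where $\alpha$ is necessarily a root of $\mf h$.

For $\phi\in\Hom(U,\Zl)$ and $X\in\mf h$, define $\phi*X\in\Hom_R(U,\mf h)$ by
$$(\phi*X)(y)=\sum_{g\in\Delta}\phi(g^{-1}y)\,gX.$$
These maps span $\Hom_R(U,\mf h)$. So the $X$ such that $\phi*X$ vanishes in $\Ob$ for all $\phi$ form a proper subspace $\mf k$ of $\mf h$. It is $\Delta$-stable, hence contains no simple ideal. For $g\in P(E)$ near $1$ we may replace $(x,\mf t,\alpha)$ by $(x',g\mf t,\alpha\circ g^{-1})$, where $x'$ is near $x$ and $\xi(x')=g\xi(x)$. This preserves the conclusions of Lemma \ref{lie}. The lines $g\g_\alpha$ for such $g$ span a simple ideal, so we may assume $\g_\alpha\not\subset\mf k$. Choose $\phi$ such that $\phi*\g_\alpha$ is nonzero in $\Ob$. After scaling, $x\in l^e\mf aJ$ and $\phi\in l^{3e}\Hom(U,\Zl)$. Put $H=\xi(x)$ and $t=\alpha(H)$.

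Let $j$ be large, and put $n=l^j$ and $\Omega=K(\mu_{l^{4j}})$. Every element of $\mf a(C_{\Sigma_j}/n)$ is the image of an element of $[\Gamma_F,\Gamma_K]\subset\Gamma_\Omega$. So Lemma \ref{indep} gives $\gamma\in\Gamma_\Omega$ with $\beta(\gamma)=(x,\phi)$. Choose an integer $k$ divisible by $n^2$ with $k\log u\equiv l^{3j}t\pmod{l^{4j}}$. Then $\beta(\gamma\gamma_0^k)=\beta(\gamma)$. Chebotarev's theorem, applied to $\gamma\gamma_0^k$, gives an auxiliary prime $q\notin\Sigma_j$ with
$$\beta(\Fr_{\mf Q})=(x,\phi),\qquad l^{-3j}\log\Nm q\equiv t\pmod{l^j}.$$
Adjoin it, with a generator $\varpi$ whose image in $J/n$ is $-x$. Along a subsequence, the new limit map is
$$\iota'(y)=\iota(y)+\sum_{g\in\Delta}\phi(g^{-1}y)\,g\tau\quad(y\in U),\qquad\iota'(\varpi)=-x+\sigma+\lambda\tau$$
for some $\lambda\in R$, over which we have no control. Extend $\xi$ by $\xi(\sigma)=H$ and $\xi(\tau)=0$. Then $\xi\iota'=0$, and with the condition of type II at $(t,H,0)$ we have a new system.

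Its map \eqref{selmer} is the map $V\times\ker\alpha\times\g_\alpha\to\Hom_R(U,\g)\times\g$ given by
$$(\psi',H',X')\mapsto\big(\psi'\iota+\phi*X',\ H'-\psi'(x)+\lambda X'\big).$$
Since $\psi\iota=0$ and $\psi(x)\notin\ker\alpha$, the image contains $0\times\g$. So, whatever $\lambda$ is, the new obstruction space is the quotient of $\Ob$ by the line $\phi*\g_\alpha$.
\end{proof}

\subsection{Return from the limit}
Fix a system with $\Ob=0$, and put $L_i^\circ=L_i\cap\Lambda^2$. For $M=\Lambda/l^N$ and $j\geq N$, evaluation at $(\sigma_i,\tau_i)$ identifies the $M$-valued cocycles at $q_{i,j}$ with $M^2$.

\begin{lem}\label{finite}
There is an integer $a$ such that, for every $N$, the following hold for all large $j$.
\begin{enumerate}
\item A class $o\in H^2(\Gamma_{F,\Sigma_j},M)$ that is trivial at every $q_{i,j}$ is killed by $l^a$.
\item For any $z_i\in M^2$ $(i\in I)$, there are a cocycle $z:\Gamma_{F,\Sigma_j}\to M$ and elements $y_i\in L_i^\circ$ such that $z$ restricts to $y_i-l^az_i$ at $q_{i,j}$.
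\end{enumerate}
\end{lem}
\begin{proof}
Let $V^\circ=V\cap\Hom_R(J,\Lambda)$. Since $\Ob=0$ and $\operatorname{Ext}^1_R(U,\Lambda)$ is finite, there is $a_1$, independent of $N$, such that every element of $l^{a_1}\Hom_R(U,M)$ is the reduction of $\psi\iota$ for some $\psi\in V^\circ$. Put $a=a_0+a_1+2\delta$, and take $j\geq N$ with $\iota_j\equiv\iota\pmod{l^N}$.

In (1), the class $l^{a_0}\res o$ is locally trivial, so it comes from $\Hom(U,M)$ in \eqref{PT}. Summing over $\Delta$, we see that $|\Delta|l^{a_0}\res o$ comes from $\Hom_R(U,M)$, and so is killed by $l^{a_1}$. Corestriction gives $l^ao=0$.

In (2), let $f\in\Hom_R(J,M)$ vanish on $J_S$ and send $(\sigma_i,\tau_i)$ to $z_i$. Choose $\psi\in V^\circ$ with $\psi\iota\equiv l^{a_1}f\iota$. By \eqref{PT}, $\psi-l^{a_1}f$ is a $\Delta$-invariant homomorphism on $\Gamma_{K,\Sigma_j}$. Take $z$ to be $l^{a-a_1}|\Delta|^{-1}$ times its corestriction.
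\end{proof}

\begin{proof}[Proof of Theorem \ref{deform}]
Take $a$ from Lemma \ref{finite} and put $N=2a+1$. Choose $b\geq0$ with $l^b\xi\in|\Delta|\Hom_R(J,\Lambda)$. As the $\Phi_i$ are analytic, we can choose $k$ such that for all $t'\in t_i+l^k\Zl$, $x\in l^kL_i^\circ$, $y\in L_i^\circ$ and $\mu\geq k$, we have $\Phi_i(t',x)\in l^{-b}\Lambda^2$ and
\begin{equation}\label{taylor}
\Phi_i(t',x+l^\mu y)\equiv\Phi_i(t',x)+l^\mu y\pmod{l^{\mu+N}\Lambda^2}.
\end{equation}
We take $k$ so large that any elements congruent to the $\xi(\tau_i)$ modulo $l^k\Lambda$ still span $\g$ over $\Ql$.

Now fix one $j$, large in terms of all these constants and $m_0$. Put $m=3j$ and $\nu_0=m+k+2a$. Since $\exp(l^mt_{i,j})=\Nm q_{i,j}$, each $x\in l^kL_i^\circ$ defines a local representation $\rho_{i,x}$ at $q_{i,j}$ by
$$\rho_{i,x}(\sigma_i)=\exp\big(l^m\Phi_i^1(t_{i,j},x)\big),\qquad\rho_{i,x}(\tau_i)=\exp\big(l^m\Phi_i^2(t_{i,j},x)\big).$$
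For $\nu\geq\nu_0$ we construct a representation $r_\nu$ of $\Gamma_{F,\Sigma_j}$ of level $\nu$ whose restriction at each $q_{i,j}$ is the reduction of $\rho_{i,x_i}$ for some $x_i\in l^kL_i^\circ$.

As $\xi\iota=0$ and $j$ is large, \eqref{PT} and corestriction give a cocycle $z:\Gamma_{F,\Sigma_j}\to\Lambda/l^{b+k+2a}$ whose restriction to $\Gamma_K$ corresponds to $l^b\xi$. Put $r_{\nu_0}=\exp(l^{m-b}z)\rho_0$. Since $t_{i,j}$ is close to $t_i$, it has the required restrictions, with $x_i=0$.

Suppose that $r_\nu$ is given. Its obstruction class is trivial at the $q_{i,j}$. By Lemma \ref{finite}(1), $r_\nu\bmod P_{\nu-a}$ lifts to a representation $r'$ of $\Gamma_{F,\Sigma_j}$ of level $\nu-a+N$. At $q_{i,j}$ we have $r'=\exp(l^{\nu-a}z_i)\rho_{i,x_i}$ with $z_i\in M^2$. Take $z$ and $y_i$ from Lemma \ref{finite}(2), and put
$$r_{\nu+1}=\exp(l^{\nu-2a}z)\,r'\pmod{P_{\nu+1}}.$$
This is a homomorphism, because $\nu+1=\nu-2a+N$. At $q_{i,j}$ it equals $\exp(l^{\nu-2a}y_i)\rho_{i,x_i}$. By \eqref{exp} and \eqref{taylor}, this is the reduction of $\rho_{i,x_i'}$ for $x_i'=x_i+l^{\nu-2a-m}y_i$. The induction is complete.

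Since $r_{\nu+1}\equiv r_\nu\pmod{P_{\nu-2a}}$, the $r_\nu$ converge uniformly to a homomorphism $\rho:\Gamma_{F,\Sigma_j}\to\mc G$. It is congruent to $r_{\nu_0}$ modulo $P_{m+k}$, hence to $\rho_0$ modulo $P_{m-b}$. Moreover $l^{-m}\log\rho(\tau_i)\equiv\xi(\tau_i)\pmod{l^k\Lambda}$. So the $\Ql$-Lie algebra of the compact group $\rho(\Gamma_K)\subset P(E)$ is all of $\g$, and this group is open in $P(E)$.
\end{proof}

\section{Deforming into perfect groups}

We keep the notation of Section \ref{setup}. We no longer assume that $P$ is semisimple or that $\g^\Delta=0$, and we allow infinitely many primes to ramify.

\begin{thm}\label{perfect}
Suppose that $P$ is perfect and has a Levi subgroup split over $E$. Let $\eta:\Gamma_F\to\Lie G\cap M_d(\mc O)$ be a cocycle for the action through $\rho_0$. For every large $m$ there is a homomorphism $\rho:\Gamma_F\to\mc G$, congruent to $\exp(l^m\eta)\rho_0$ modulo $P_m$, whose image contains an open subgroup of $P(E)$.
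\end{thm}

Let $P'$ be the Levi subgroup, which is semisimple. The $P(E)$-conjugates of its root vectors span an ideal of $\g$ containing $\Lie P'$. The quotient is nilpotent and perfect, hence zero. So we can choose such conjugates $X_1,\dots,X_s\in\Lambda$ forming a $\Ql$-basis of $\g$. Choose $b$ with $l^b\Lambda\subset\sum_i\Zl X_i$, and $h_i\in\g$ with $[h_i,X_i]=X_i$.

\begin{lem}\label{generate}
Let $m$ be large. If $X_i'\equiv X_i\pmod{l^{b+1}\Lambda}$, then the closed group generated by the $\exp(l^mX_i')$ contains $P_{m+b}$.
\end{lem}
\begin{proof}
The $X_i'$ span the same $\Zl$-lattice as the $X_i$. For $\nu\geq m+b$ and $Y\in l^\nu\Lambda$, write $Y=\sum_ic_iX_i'$ with $c_i\in l^{\nu-b}\Zl$. Then $\exp Y\equiv\prod_i\exp(c_iX_i')$ modulo $P_{2(\nu-b)-1}\subset P_{\nu+1}$. The lemma follows by successive approximation.
\end{proof}

\begin{lem}\label{local}
For each large $\nu$ there is $\nu'\geq\nu$ with the following property. Let $r$ have level $\nu$, and let $q$ be an auxiliary prime with $\Nm q\equiv1\pmod{l^{\nu'}}$. Suppose that $r(\sigma)$ is represented by an element of $G_{\nu'}$, and that $r(\tau)=\exp(cX_i)$ for some $i$ and some $c\in l^2\Zl$. Then $r|_{\Gamma_{F_q}}$ lifts to $\mc G$.
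\end{lem}
\begin{proof}
The group $P'$ acts trivially on $\Lie G/\g$. By complete reducibility, $\Lie G$ is the sum of $\g$ and the centralizer of $X_i$. So for large $\nu'$, every element of $G_{\nu'}$ lies in $gP_\nu$ for some $g\in G_\nu$ centralizing $X_i$. Take such a $g$ for $r(\sigma)$. For large $\nu'$ the required lift is given by $\sigma\mapsto g\exp(\log(\Nm q)h_i)$ and $\tau\mapsto\exp(cX_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perfect}]
Put $a=a_0+5e+b+\delta$, $N=2a+1$ and $k=2a+b+1$. Let $m$ be large in terms of these; in particular $G_m\subset G^0$, so $[G_m,G_m]\subset P_{2m}$. Call a representation of level $\nu$ \emph{good} if its restriction to $\Gamma_{F_v}$ lifts to $\mc G$ for every $v\notin S$. This is automatic at unramified places. We construct good representations $r_\nu$ for $\nu\geq m+k$, with $r_{\nu+1}\equiv r_\nu\pmod{P_{\nu-2a}}$.

The map $\exp(l^m\eta)\rho_0$ is a homomorphism modulo $G_{2m-1}$. It is also one modulo $P$, as $G^0/P$ is commutative. So it defines a representation $r'$ of level $m+k$. It is unramified outside $S$, because $\Zl$-extensions are unramified outside $l$. Take $\nu'$ from Lemma \ref{local} for this level. Let $\Omega$ be the compositum of $K(\mu_{l^{\nu'}})$ and the field cut out by $r'$ modulo $G_{\nu'}$. It is abelian over $K$, hence admissible. Apply Corollary \ref{scholz} with $\Sigma=S$, $n=l^k$ and $z_v=0$, and put $r_{m+k}=\exp(l^mz)r'$. This is good by Lemma \ref{local}, and $r_{m+k}(\Gamma_K)$ contains the $\exp(l^mX_i)$.

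Suppose that $r_\nu$ is given, and let $o\in H^2(F,M)$ be its obstruction class. It is trivial outside $S$, so $l^{a_0}\res o\in H^2(K,M)$ is everywhere locally trivial. Since $\mu_{l^2}\subset K$, the Grunwald--Wang theorem and duality show that $l^{a_0}\res o=0$. Hence $l^ao=0$, and $r_\nu\bmod P_{\nu-a}$ lifts to some $r'$ of level $\nu-a+N$. Let $\Sigma\supset S$ be a finite set containing its ramified places. For $v\in\Sigma\setminus S$ choose a local lift $\rho_v$ of $r_\nu$ to $\mc G$, and write $\rho_v\equiv\exp(l^{\nu-a}z_v)r'$ with $z_v$ a cocycle in $M$. For $v\in S$ put $z_v=0$. Take $\nu'$ from Lemma \ref{local} for level $\nu+1$. Let $\Omega_1$ be the field cut out over $K$ by $r'$ modulo $G_{\nu'}$, and put $\Omega=\Omega_1(\mu_{l^{\nu'}})$.

We claim that $\Omega$ is admissible for $n=l^N$. Let $\mc H\subset G_m$ be the preimage of $r'(\Gamma_K)$. As $r'\equiv r_{m+k}\pmod{P_{m+b+1}}$, Lemma \ref{generate} gives $\mc H\supset P_{m+b}$. Since $m\geq b+2N$, every element of $[\mc H,\mc H]\subset P_{2m}$ is an $n^2$-th power in $\mc H$. So every element $y$ of the commutator subgroup of $\Gal(\Omega/K)$ has the form $h^{n^2}y'$, with $y'$ in the central subgroup $\Gal(\Omega/\Omega_1)$. Let $f:\Gal(\Omega/K)\to\mu_n$ be a cocycle, written additively. The elements $y$, $h^n$ and $y'$ fix $\mu_n$, so $f(y)=nf(h^n)+f(y')=f(y')$. As $y'$ commutes with $\gamma_0$, we get $(u-1)f(y)=0$. Thus $(u-1)f$ factors through the abelianization, where $u-1$ kills $H^1$. This proves the claim.

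Corollary \ref{scholz} now gives a cocycle $z$ with class $l^az_v$ at the finite places of $\Sigma$. Put $r_{\nu+1}=\exp(l^{\nu-2a}z)r'\bmod P_{\nu+1}$. At $v\in\Sigma\setminus S$ it is conjugate to the reduction of $\rho_v$. At the new auxiliary primes it lifts by Lemma \ref{local}, as they split completely in $\Omega$. So $r_{\nu+1}$ is good.

The uniform limit $\rho$ of the $r_\nu$ is congruent to $r_{m+k}$ modulo $P_{m+b+1}$. By Lemma \ref{generate}, its image contains $P_{m+b}$.
\end{proof}

\section{Linear algebraic groups as monodromy groups}

We return to the notation of Theorem \ref{main}.

\begin{lem}\label{abelian}
Conditions (b) and (c) together are equivalent to the existence of a $\pi_0(G)$-equivariant linear map $\eta:Y_\theta\to\Lie A$ whose image lies in the Lie algebra of no proper closed subgroup of $A$.
\end{lem}
\begin{proof}
Write $\eta=(\eta_s,\eta_u)$. A proper closed subgroup of $A$ is killed by a nontrivial homomorphism to $\mathbb G_m$ or $\mathbb G_a$. So the condition says that $\eta_u$ is surjective and that $d\chi\circ\eta_s\neq0$ for every nontrivial character $\chi$ of $A_s$. Such an $\eta_u$ exists exactly when (c) holds.

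If (b) fails for $W$, take a nontrivial $\chi$ that vanishes on a stable complement of $W$. Then $d\chi\circ\eta_s=0$ for all $\eta_s$. Conversely, assume (b) and let $\chi$ be nontrivial. It is nonzero on some simple $W$, and then its translates span the dual of $W$. So $d\chi$ vanishes on no nonzero stable subspace of $W\otimes\bQl$. By (b), the $\eta_s$ with $d\chi\circ\eta_s=0$ form a proper subspace of $\Hom_{\pi_0(G)}(Y_\theta,\Lie A_s)$. As $\bQl$ is uncountable, these countably many subspaces do not cover it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\rho$ exists. Then (a) holds with $g_v=\rho(c_v)$. The logarithm of the induced map $\Gamma_{F_\theta}\to A(\bQl)$ gives an equivariant map $\eta:Y_\theta\to\Lie A$. If its image lay in $\Lie A'$ for a proper closed subgroup $A'$, then $\Gamma_{F_\theta}$ would have finite image in $A/A'$, contrary to density. So (b) and (c) hold.

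Conversely, assume (a)--(c). By Mostow's theorem \cite{mos}, $G$ is the semidirect product of its unipotent radical and a reductive subgroup, and every finite subgroup is conjugate into the latter by an element of the former. Proposition \ref{artin}, applied to this reductive subgroup, gives a lift $\rho_0$ of $\theta$ with finite image and with each $\rho_0(c_v)$ conjugate to $g_v$ under $G^0$.

Take $\eta$ from Lemma \ref{abelian}. By corestriction, it extends from $\Gamma_{F_\theta}$ to a cocycle on $\Gamma_F$. We regard it as a cocycle in $\Lie G$ by means of a $\rho_0$-equivariant section of $\Lie G\to\Lie A$. If $G^0$ is reductive, we use the section onto the center of $\Lie G$. Choose a finite Galois extension $E/\Ql$ over which all these data are defined and a Levi subgroup of $P$ is split. Scale $\eta$ so that its values are integral.

If $G^0$ is not reductive, take $\rho$ from Theorem \ref{perfect}. If $G^0$ is reductive, then $\g^\Delta=0$. In this case take $\rho_1\equiv\rho_0\pmod{P_m}$ from Theorem \ref{deform}, and put $\rho=\exp(l^m\eta)\rho_1$. As $\exp(l^m\eta)$ is a cocycle in the center of $G^0$, this is a finitely ramified homomorphism, and $\rho(\Gamma_K)$ has the same commutators as $\rho_1(\Gamma_K)$.

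In both cases $\rho$ lifts $\theta$. The Zariski closure of its image contains $P$, because open subgroups of $P(E)$ are dense in $P$ and $P=[P,P]$. The image of $\Gamma_K$ in $A$ is $\exp(l^m\eta(\Gamma_K))$, which is dense by the choice of $\eta$. So $\rho$ has Zariski-dense image in $G$. Finally, the $G^0$-conjugacy classes in $\{g\in G:g^2=1\}$ are open, since $H^1(\Z/2,\Lie G)=0$. As $\rho\equiv\rho_0\pmod{G_m}$, each $\rho(c_v)$ is $G^0$-conjugate to $g_v$ when $m$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
Apply Theorem \ref{deform}, with $E=\Ql$, to the derived group $P$ and the representation of Proposition \ref{artinZl}. We get a finitely ramified $\rho_1:\Gamma_\Q\to P(\Zl)$ with open image. It is trivial on complex conjugation, because $P_{m_0}$ is torsion-free for large $m_0$. If the center of $G$ is finite, we are done. Otherwise, multiply $\rho_1$ by the composite of $\kappa^2$ with a nontrivial central cocharacter. The Lie algebra of the new image contains $[\g,\g]=\g$ and surjects onto $\Lie G/\g$, so the image is open.
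\end{proof}

\end{document}
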